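\documentclass{amsart}
\usepackage{amssymb}

\renewcommand{\phi}{\varphi}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\NA}{\mathrm{NA}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Twisted K\"ahler-Einstein metrics beyond the threshold]{Twisted K\"ahler-Einstein metrics beyond the stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the twisted K\"ahler-Einstein equation on projective manifolds in a range where stability fails, allowing twisting forms of any sign. Outside a countable set of Einstein constants, a solution exists as soon as a certain affine variety of destabilizers is not contractible. The known criterion, stability, is the case in which this variety is empty.
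\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a connected projective manifold of dimension $n$, with a K\"ahler class $\alpha$. Given $t>0$ and a smooth closed real $(1,1)$-form $\beta\in c_1(M)-t\alpha$ of any sign, we look for metrics $\omega\in\alpha$ satisfying
\begin{equation}\label{eq:tKE}
\Ric(\omega)=t\omega+\beta.
\end{equation}
Fix a K\"ahler metric $\omega_0\in\alpha$, and choose a volume form $\mu$ with $\Ric(\mu)=t\omega_0+\beta$. Write $\MA(\phi)$ for $(\omega_0+dd^c\phi)^n$ scaled to have unit mass, where $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Then \eqref{eq:tKE} becomes
\begin{equation}\label{eq:MA}
\MA(\phi)=\frac{e^{-t\phi}\mu}{\int_M e^{-t\phi}\mu}.
\end{equation}
This is the Euler-Lagrange equation of the Ding functional
\[ \DD^t_\mu(\phi)=-\log\int_M e^{-t\phi}\mu-tE(\phi), \]
where $E$ is the Monge-Amp\`ere energy, with $dE=\MA$ and $E(0)=0$. The stability threshold $\delta(\alpha)>0$ is the supremum of the $t$ for which $\DD^t_\mu$ is bounded below. Below the threshold, \eqref{eq:tKE} can be solved for every $\beta$ by minimization. We are interested in $t>\delta(\alpha)$, where there are no minimizers.

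Call a line bundle $B$ \emph{$t$-admissible} if $K_M+B$ is basepoint free and $c_1(B)-t\alpha$ is a K\"ahler class, and let $W=H^0(M,K_M+B)$. In Section~\ref{sec:stab} we attach to each proper subspace $V\subset W$ a threshold $\tau(V)\geq\delta(\alpha)$. When $\alpha=c_1(L)$ this is an algebraic invariant: $\tau(V)<t$ exactly when $V$ contains the sections of a multiplier-type ideal coming from a test configuration (Proposition~\ref{prop:alg}). The set
\[ \Sigma_t=\{\Xi\in\mathrm{End}(W)\,:\,\mathrm{tr}\,\Xi=1,\ \tau(\ker\Xi)\leq t\} \]
turns out to be an affine algebraic variety, and it does not depend on $\beta$. Our main theorem says that its topology forces solutions to exist.

\begin{thm}\label{thm:main}
There is a well-ordered, and hence countable, set $\Gamma\subset[\delta(\alpha),\infty)$, depending only on $(M,\alpha)$, with the following property. If $t\notin\Gamma$, and $\Sigma_t$ is not contractible for some $t$-admissible $B$, then \eqref{eq:tKE} has a smooth solution for every $\beta\in c_1(M)-t\alpha$.
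\end{thm}

The empty set counts as non-contractible, so this includes the case $t<\delta(\alpha)$. The set $\Gamma$ consists of values of $\tau$. It also contains every value of $t$ at which solutions can blow up with bounded energy.

\begin{thm}\label{thm:compact}
Suppose that $t_j\to t\notin\Gamma$ and $\mu_j\to\mu$ smoothly, and let $\phi_j$ solve \eqref{eq:MA} for $(t_j,\mu_j)$, with $\sup\phi_j=0$. If $\DD^{t_j}_{\mu_j}(\phi_j)$ is bounded below, then a subsequence of the $\phi_j$ converges smoothly.
\end{thm}

The hypothesis of Theorem~\ref{thm:main} can often be checked without computing $\Sigma_t$. For a group $G$ of automorphisms preserving $\omega_0$, let $\delta_G(\alpha)$ be the threshold defined using only $G$-invariant potentials.

\begin{cor}\label{cor:examples}
Let $t\notin\Gamma$. In each of the following cases \eqref{eq:tKE} has a solution for every $\beta\in c_1(M)-t\alpha$.
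\begin{itemize}
\item[(a)] $M$ is an abelian variety, and $\alpha$, $t$ are arbitrary.
\item[(b)] A finite $p$-group $G$ acts on $(M,\omega_0)$, and $t<\delta_G(\alpha)$. Here $\beta$ need not be invariant.
\item[(c)] $M=\PP^n$, $\alpha=c_1(M)$, and $1<t<\frac{n+2}{n+1}$.
\end{itemize}
\end{cor}

For $\beta\geq0$ the solvability of \eqref{eq:tKE} is a question of stability. The case $\beta=0$ is the theorem of Chen-Donaldson-Sun~\cite{CDS}, and positive forms were treated by Datar-Sz\'ekelyhidi~\cite{DSz}. Ross-Sz\'ekelyhidi~\cite{RS} showed that twisted K-stability suffices for non-negative forms that are averages of divisors, and Berman-Boucksom-Jonsson~\cite{BBJ} allowed positive currents, assuming uniform stability. Zhang~\cite{Zh} removed the sign condition, by identifying $\delta(\alpha)$ with the invariant of Fujita-Odaka~\cite{FO} when $\alpha$ is an ample class. Darvas-Zhang~\cite{DZ} recently extended this to big classes on klt pairs, and remarked that without a sign condition stability is unlikely to be necessary. All of these results produce minimizers, so none of them goes past $t=\delta(\alpha)$.

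Past the threshold we know of a general theory only for $n=1$, where \eqref{eq:MA} is the mean field equation. There the blow-up values are quantized, by Brezis-Merle~\cite{BM} and Li-Shafrir~\cite{LS}. Solutions were found by Ding-Jost-Li-Wang~\cite{DJLW}, by Chen-Lin~\cite{CL} using a degree formula, and by Djadli~\cite{Dj} using the non-contractibility of spaces of formal barycenters. Theorems~\ref{thm:main} and~\ref{thm:compact} are counterparts of these results in all dimensions, with $\Sigma_t$ in place of the barycenter space. We do not obtain everything that is known for $n=1$. In particular we do not know whether the lower bound on the energy in Theorem~\ref{thm:compact} can be removed.

The proof uses no analysis of bubbles. Although the Ding functional is not geodesically convex, we show that it is the minimum of a finite dimensional family of convex functionals, parametrized by $\Xi$. Each solution of \eqref{eq:MA} is a global minimizer of one of them. The convexity comes from Berndtsson's theorem~\cite{Ber09}, applied to dual norms as in Berndtsson-Lempert~\cite{BL}. In Section~\ref{sec:stab} we study the thresholds of these functionals and prove a Noetherian property, whose role is similar to that of the finiteness lemma for Futaki invariants in \cite{RS}. Theorems~\ref{thm:main} and~\ref{thm:compact} are proved in Section~\ref{sec:proof}. In Section~\ref{sec:examples} we prove Corollary~\ref{cor:examples}, and show that neither hypothesis of Theorem~\ref{thm:main} can be dropped.

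\section{Destabilizing subspaces}\label{sec:stab}
Let $\HH$ be the space of continuous $\omega_0$-psh functions, with the uniform norm, and let $\EE^1$ be the space of finite energy potentials. We write $J(\phi)=\sup\phi-E(\phi)$ and
\[ \EE_R=\{\phi\in\EE^1\,:\,\sup\phi=0,\ J(\phi)\leq R\}. \]
We will use the following standard facts, for which see \cite{Chen,BBGZ,GZ,Ding}.

\begin{itemize}
\item[(P1)] Let $\Omega\subset\CC$ be a disc or an annulus. For a continuous family $\phi_\zeta\in\HH$, $\zeta\in\partial\Omega$, the largest $\omega_0$-psh function $\Phi$ on $\Omega\times M$ with these boundary values is continuous up to the boundary, and $z\mapsto E(\Phi_z)$ is harmonic. The map from the boundary data to $\Phi$ is $1$-Lipschitz in the uniform norm. In particular any $\phi_0,\phi_1\in\HH$ are joined by a geodesic $\phi_s$, along which $E$ is affine, and $|\phi_s-\phi_{s'}|\leq|s-s'|\sup|\phi_0-\phi_1|$. If $\sup\phi=0$, then the geodesic from $0$ to $\phi$ satisfies $\phi\leq\phi_s\leq0$, so $J(\phi_s)=sJ(\phi)$.
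\item[(P2)] The set $\EE_R$ is compact in $L^1$, and $E$ is upper semicontinuous on it. For every $p<\infty$ the map $(t,\phi)\mapsto e^{-t\phi}$ is continuous from $(0,\infty)\times\EE_R$ to $L^p$. Every element of $\EE^1$ is a decreasing limit of smooth K\"ahler potentials, along which $E$ converges.
\item[(P3)] For $0\leq a\leq1$ we have $J(a\phi)\leq a^{1+1/n}J(\phi)+C$, where $C$ depends only on $\omega_0$.
\end{itemize}

Let $B$ be a line bundle with a smooth metric $h$ whose curvature is at least $T\omega_0$, and let $W=H^0(M,K_M+B)$. Each $\sigma\in W$ determines a measure $|\sigma|^2_h$ on $M$, and for a function $u$ we set
\[ \Vert\sigma\Vert_u^2=\int_M|\sigma|_h^2\,e^{-u}. \]
We use the same notation for the dual norm on $W^*$, which is increasing in $u$. For a non-zero linear map $\Xi=(\Xi_1,\ldots,\Xi_r):W\to\CC^r$ we put $\Vert\Xi\Vert^2_u=\sum_a\Vert\Xi_a\Vert_u^2$.

\begin{defn}
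For $t>0$ let
\[ D^t_\Xi(\phi)=\log\Vert\Xi\Vert^2_{t\phi}-tE(\phi),\qquad g_t(\Xi)=\inf_{\HH}D^t_\Xi. \]
The threshold of $\Xi$ is $\tau(\Xi)=\sup\{t\,:\,g_t(\Xi)>-\infty\}$.
\end{defn}

The functional $D^t_\Xi$ is unchanged by adding a constant to $\phi$, and by (P2) its infimum over $\EE^1$ is also $g_t(\Xi)$. Changing $h$ changes it by a bounded amount. If $\ker\Xi\subset\ker\Xi'$, then the components of $\Xi'$ are linear combinations of those of $\Xi$, so $D^t_{\Xi'}\leq D^t_\Xi+C$. Hence $\tau(\Xi)$ depends only on $V=\ker\Xi$. We also denote it by $\tau(V)$, and it decreases as $V$ grows. By testing $\Xi$ on one section outside its kernel we see that
\begin{equation}\label{eq:DgeqDing}
D^t_\Xi\geq\DD^t_\mu-C
\end{equation}
for any volume form $\mu$. In particular $\tau(\Xi)\geq\delta(\alpha)$.

The theorem of Berndtsson~\cite{Ber09} (see \cite{BP} for non-smooth weights) gives the following.
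\begin{itemize}
\item[(P4)] If $0<t<T$, $\Phi$ is continuous and $\omega_0$-psh on $\Omega\times M$, and $\Xi(z)$ is holomorphic in $z\in\Omega$, then $\log\Vert\Xi(z)\Vert^2_{t\Phi_z}$ is subharmonic.
\end{itemize}
Together with (P1), this shows that $D^t_\Xi$ is convex along geodesics when $t<T$.

\begin{lem}\label{lem:threshold}
The threshold has the following properties.
\begin{itemize}
\item[(a)] If $t<\tau(\Xi)$, then $D^t_\Xi\geq\kappa J-C$ for some $\kappa,C>0$.
\item[(b)] If $\tau(\Xi)\leq c<t<T$, then there is a constant $C$ such that for each $R\geq1$ some $\phi\in\HH\cap\EE_R$ satisfies $D^t_\Xi(\phi)\leq C-\kappa R$. Here $\kappa>0$ depends only on $n,c,t$, and is continuous in $t$.
\item[(c)] Let $t_j\to t\in(0,T)$ and $\Xi_j\to\Xi\neq0$, and let $h_j\to h$ uniformly, each with curvature at least $T\omega_0$. Write $D_j$ for the corresponding functionals. If there are $\phi_j\in\HH$ with $J(\phi_j)\to\infty$ and $D_j(\phi_j)\leq C$, then $\tau(\Xi)\leq t$.
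\end{itemize}
\end{lem}
\begin{proof}
Let $t'<t$ and $\sup\phi=0$, and put $\phi'=(t'/t)\phi$. Since $t\phi'=t'\phi$, (P3) gives
\begin{equation}\label{eq:scale}
D^t_\Xi(\phi')\leq D^{t'}_\Xi(\phi)-t'\big(1-(t'/t)^{1/n}\big)J(\phi)+C.
\end{equation}
So if $D^t_\Xi$ is bounded below, then $D^{t'}_\Xi\geq\kappa J-C$ for each $t'<t$. This proves (a).

For (b), take $t'=(c+t)/2$. The functional $D^{t'}_\Xi$ is unbounded below, but it is bounded below on $\EE_R$ by (P2). We can therefore find $\phi\in\HH$ with $\sup\phi=0$, $J(\phi)\geq R$ and $D^{t'}_\Xi(\phi)\leq D^{t'}_\Xi(0)$. By convexity along the geodesic from $0$ to $\phi$, we can arrange that $J(\phi)=R$. Then $\phi'\in\EE_R$, and \eqref{eq:scale} gives the required bound.

For (c), fix $R$. Using convexity in the same way, for large $j$ we obtain $\psi_j\in\HH\cap\EE_R$ with $J(\psi_j)=R$ and $D_j(\psi_j)\leq C'$, where $C'$ is independent of $j$ and $R$. By (P2), $D_j-D^t_\Xi\to0$ uniformly on $\EE_R$, so $D^t_\Xi(\psi_j)\leq C'+1$ for large $j$. As $R$ is arbitrary, the conclusion of (a) fails, and so $\tau(\Xi)\leq t$.
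\end{proof}

Convexity also lets us choose almost minimizers continuously.

\begin{lem}\label{lem:select}
Let $t<T$, and let $S$ be a compact metric space. Suppose that $\Xi(x)\neq0$ and $f(x)\in\mathbf{R}$ depend continuously on $x\in S$, and that $g_t(\Xi(x))<f(x)$. Then there is a continuous map $\phi:S\to\HH$ with $D^t_{\Xi(x)}(\phi(x))<f(x)$ for all $x$.
\end{lem}
\begin{proof}
Cover $S$ by open sets $U_1,\ldots,U_l$, with $\psi_i\in\HH$ such that $D^t_{\Xi(x)}(\psi_i)<f(x)$ for $x\in U_i$. Choose continuous $\theta_i:S\to[0,1]$ supported in $U_i$, so that the sets $\{\theta_i=1\}$ cover $S$. Let $\phi^0=0$, and let $\phi^i(x)$ be the point at time $\theta_i(x)$ on the geodesic from $\phi^{i-1}(x)$ to $\psi_i$. These maps are continuous by (P1). For each $x$ there is an $i$ with $\phi^i(x)=\psi_i$ and $x\in U_i$. The required inequality holds at that step, and the later steps preserve it by convexity. So we can take $\phi=\phi^l$.
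\end{proof}

We now come to the Noetherian property of the threshold. The first step of the proof is a minimum principle in the spirit of Kiselman~\cite{Kis}.

\begin{prop}\label{prop:closed}
For $c<T$, the set $Y_c=\{[\Xi]\,:\,\tau(\Xi)\leq c\}$ is Zariski closed in $\PP(\mathrm{Hom}(W,\CC^r))$.
\end{prop}
\begin{proof}
Fix $t\in(c,T)$. We first show that $g_t$ is psh or identically $-\infty$. It is upper semicontinuous, being an infimum of continuous functions. Let $\Xi(z)\neq0$ be holomorphic near the closed unit disc, and let $f$ be a continuous function on the circle with $f(\zeta)>g_t(\Xi(\zeta))$. Lemma~\ref{lem:select} gives a continuous family $\phi_\zeta$ with $D^t_{\Xi(\zeta)}(\phi_\zeta)<f(\zeta)$, which we extend to the disc using (P1). By (P4) the function $D^t_{\Xi(z)}(\Phi_z)$ is subharmonic, so $g_t(\Xi(0))$ is at most the average of $f$. Letting $f$ decrease to $g_t(\Xi(\zeta))$ gives the submean inequality. Note also that $g_t(a\Xi)=g_t(\Xi)+\log|a|^2$, so $g_t$ is a weight on $\mathcal{O}(1)$.

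Next let $[\Xi]\in Y_c$, and take $\phi\in\EE_R$ as in Lemma~\ref{lem:threshold}(b). Since $\phi\leq0$, for any $\Xi'$ we have $\Vert\Xi'-\Xi\Vert_{t\phi}\leq\Vert\Xi'-\Xi\Vert_0$. Therefore
\[ g_t(\Xi')\leq C+\max\big\{-\kappa R,\ \log\Vert\Xi'-\Xi\Vert_0^2+tR\big\}. \]
For $\Xi'$ near $\Xi$ we choose $R$ to make the two terms equal, and obtain
\begin{equation}\label{eq:lelong}
g_t(\Xi')\leq C+\frac{\kappa}{t+\kappa}\log\Vert\Xi'-\Xi\Vert_0^2.
\end{equation}
The constant $\kappa$ does not depend on the point of $Y_c$.

Let $Z$ be an irreducible component of the Zariski closure of $Y_c$, and let $\tilde Z\to Z$ be a resolution. Suppose that $g_t$ is not identically $-\infty$ over $Z$. Then it defines a closed positive current on $\tilde Z$. By \eqref{eq:lelong} this current has Lelong number at least $\kappa/(t+\kappa)$ at each point over $Y_c$. By Siu's theorem~\cite{Siu} such points lie in a proper closed analytic subset, which contradicts the density of $Y_c\cap Z$ in $Z$. Thus $\tau\leq t$ on $Z$. This holds for all $t\in(c,T)$, so $Z\subset Y_c$.
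\end{proof}

Take $r=\dim W$, so that every proper subspace is the kernel of some $\Xi$. We find that $\Sigma_t$ is an affine variety for $t<T$. Moreover the values of $\tau$ in $(0,T)$ form a well-ordered set, since a strictly decreasing sequence of values would give a strictly decreasing chain of subvarieties.

To define $\Gamma$, fix a very ample line bundle $A$ such that $K_M+A$ is basepoint free. Let $e_0,\ldots,e_l$ be a basis of its sections, and $h_A=(\sum|e_i|^2)^{-1}$. Replacing $A$ by a multiple, we can assume that the curvature of $h_A$ is at least $\omega_0$. Let $W_m=H^0(M,K_M+mA)$.

\begin{defn}
The set $\Gamma$ is the union over all $m$ of the sets
\[ \Gamma_m=\{\tau(V)\,:\,V\subsetneq W_m\}\cap(0,m-n-1). \]
\end{defn}

\begin{prop}\label{prop:Gamma}
The set $\Gamma$ is well-ordered.
\end{prop}
\begin{proof}
Each $\Gamma_m$ is well-ordered. It is enough to show that $\Gamma_{m+1}\cap(0,m-n-1)\subset\Gamma_m$, since then every bounded part of $\Gamma$ is contained in finitely many $\Gamma_m$.

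Use the metrics $h_A^m$, and let $t\leq m-n-1$ and $\phi\in\HH$. The metric $h_A^{m-n-1}e^{-t\phi}$ has non-negative curvature. Skoda's division theorem (\cite{Sk}, and \cite[Chapter 11]{Dem} for line bundles) then says that each $\sigma\in W_{m+1}$ can be written as $\sigma=\sum e_i\sigma_i$, with $\sigma_i\in W_m$ and
\[ \sum_i\Vert\sigma_i\Vert^2_{t\phi}\leq(n+1)\Vert\sigma\Vert^2_{t\phi}. \]
Given $\Xi$ on $W_{m+1}$, define $\Xi'$ on $W_m$ by $\Xi'(\sigma)=(\Xi(e_i\sigma))_{i}$. The division theorem gives $\Vert\Xi\Vert_{t\phi}\leq C\Vert\Xi'\Vert_{t\phi}$, and the opposite inequality holds because $\Vert e_i\sigma\Vert_{t\phi}\leq\Vert\sigma\Vert_{t\phi}$. So $D^t_\Xi-D^t_{\Xi'}$ is bounded for all $t\leq m-n-1$. If $\tau(\Xi)<m-n-1$, it follows that $\tau(\Xi')=\tau(\Xi)$.
\end{proof}

In the rest of this section we describe $\tau$ algebraically when $\alpha=c_1(L)$ for an ample line bundle $L$. This is not needed for the proofs of Theorems~\ref{thm:main} and~\ref{thm:compact}. Give $L$ a metric with curvature $\omega_0$. A test configuration $\lambda$ is specified by a basis $s_1,\ldots,s_N$ of sections of a very ample multiple $kL$, together with integer weights $\lambda_j$. It determines a ray in $\HH$, and a function on the divisorial valuations $v=c\cdot\mathrm{ord}_F$, $c>0$, by
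\[ U_s=\frac1k\log\sum_j e^{s\lambda_j}|s_j|^2,\qquad \phi_\lambda(v)=\frac1k\max_j\big(\lambda_j-v(s_j)\big). \]
The slope $E^{\NA}(\lambda)=\lim_{s\to\infty}E(U_s)/s$ is the normalized top self-intersection number of the compactified test configuration (see \cite{BHJ}). Writing $A_M(v)$ for the log discrepancy, we define the subspace
\[ W(\lambda,t)=\{\sigma\in W\,:\,A_M(v)+v(\sigma)+t\phi_\lambda(v)\geq tE^{\NA}(\lambda)\text{ for all }v\}. \]
For example if $B=-K_M$, so that $W=\CC$, then $W(\lambda,t)=0$ means that $\lambda$ has negative twisted Ding invariant in the sense of \cite{BBJ}.

\begin{prop}\label{prop:alg}
Let $t<T$ and $V\subsetneq W$. Then $\tau(V)<t$ if and only if $W(\lambda,t)\subset V$ for some test configuration $\lambda$.
\end{prop}
\begin{proof}
Choose $\Xi$ with kernel $V$, and abbreviate $E^{\NA}=E^{\NA}(\lambda)$. Suppose first that $W(\lambda,t)\subset V$. As $W$ is finite dimensional, $W(\lambda,t)$ is cut out by finitely many conditions $\mathrm{ord}_F(\sigma)\geq q$. For each of them there is a valuation $v=c\cdot\mathrm{ord}_F$ with
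\begin{equation}\label{eq:violate}
c\,(A_M(F)+q-1)+t\phi_\lambda(v)\leq tE^{\NA}-\epsilon,
\end{equation}
where $\epsilon>0$. Take coordinates $(z_1,z')$ at a general point of $F=\{z_1=0\}$, in which $\sigma$ pulls back to $z_1^{A_M(F)-1}\sum_i\sigma_i(z')z_1^i\,dz$. On the region $\frac12e^{-cs}<|z_1|^2<e^{-cs}$ we have $U_s\leq s\phi_\lambda(v)+C$. Integrating over this region, and using \eqref{eq:violate}, we get
\[ \Vert\sigma\Vert^2_{tU_s}\geq C^{-1}e^{(\epsilon-tE^{\NA})s}\sum_{i<q}\int|\sigma_i(z')|^2 \]
for large $s$. Summed over our finitely many conditions, the integrals on the right define a norm on $W/W(\lambda,t)$. Hence $\Vert\Xi\Vert^2_{tU_s}\leq Ce^{(tE^{\NA}-\epsilon)s}$, and $D^t_\Xi(U_s)\to-\infty$. The inequalities \eqref{eq:violate} persist, with a smaller $\epsilon$, if we decrease $t$ slightly. So $\tau(V)<t$.

For the converse we use two estimates from Zhang~\cite[Section 4]{Zh}, the second of which goes back to \cite{BBGZ}. Let the $s_j$ be orthonormal in $L^2(\omega_0^n)$. For $\psi=\frac1k\log\sum e^{\lambda_j}|s_j|^2$ with real $\lambda_j$, put $E_k(\psi)=\sum\lambda_j/kN$. Fix $\epsilon\in(0,\frac12)$, and let $k$ be sufficiently large and divisible. Given a smooth K\"ahler potential $\phi$ with $\sup\phi=0$, let $\hat\phi$ be the function $\psi$ for which the $e^{\lambda_j/2}s_j$ are orthonormal in $L^2(e^{-k(1-\epsilon)\phi}\omega_0^n)$. Then, for all such $\phi$ and $\psi$,
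\begin{equation}\label{eq:zhang}
E(\phi)\leq E_k(\hat\phi),\qquad E_k(\psi)\leq(1-\epsilon)E(\psi)+\epsilon\sup\psi+\epsilon.
\end{equation}

Suppose that $\tau(V)<t$. By Lemma~\ref{lem:threshold}(b) we can find $\kappa>0$ and $t_1\in(t-\kappa/2,t)$ such that for each large $R$ there is a $\phi\in\EE_R$ with $D^{t_1}_\Xi(\phi)\leq C-\kappa R$. We can take $\phi$ to be a smooth K\"ahler potential. Let $\theta=t_1/k(1-\epsilon)$. We choose $\epsilon$ small and then $k$ large, so that $2\epsilon t<\kappa/4$ and $t_2=k\theta/(1-\theta)\leq t$. From now on constants may depend on $k$, but not on $R$. The weights of $\hat\phi$ satisfy $\lambda_j\leq0$, so $\hat\phi\leq C$. Also $\int e^{k\hat\phi-k(1-\epsilon)\phi}\omega_0^n=N$, and so H\"older's inequality gives
\[ \Vert\sigma\Vert^2_{t_1\phi}\leq C\Vert\sigma\Vert_0^{2\theta}\,\Vert\sigma\Vert_{t_2\hat\phi}^{2(1-\theta)}\leq C\Vert\sigma\Vert^2_{t\hat\phi}. \]
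Dualizing, and using the first inequality in \eqref{eq:zhang}, we obtain
\[ \log\Vert\Xi\Vert^2_{t\hat\phi}-tE_k(\hat\phi)\leq C-\kappa R/2. \]
Consider the ray $U_s$ with weights $\lambda_j/R$, so that $U_R=\hat\phi$. These weights are non-positive, and their sum is at least $-kN$. Along the ray $E_k$ is affine, so by (P4)
\[ \log\Vert\Xi\Vert^2_{tU_s}-tE_k(U_s)\leq C-\kappa s/2\qquad\text{for }0\leq s\leq R. \]
Along a sequence $R\to\infty$ the bases and the weights converge, and we get a ray for which this holds for all $s\geq0$. On this ray $-s\leq E_k(U_s)\leq0$ and $U_s\leq C$, so the second inequality in \eqref{eq:zhang} gives $E(U_s)\geq E_k(U_s)-2\epsilon s-C$. Hence $D^t_\Xi(U_s)\leq C-\kappa s/4$. After perturbing the weights and rescaling $s$, we have a test configuration $\lambda$ with $D^t_\Xi(U_s)\leq C-\kappa's$ for some $\kappa'>0$. In particular
\begin{equation}\label{eq:growth}
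\Vert\sigma\Vert^2_{tU_s}\geq e^{(\kappa'-tE^{\NA})s-o(s)}\qquad\text{for each }\sigma\notin V.
\end{equation}

Now let $\sigma\in W(\lambda,t)$ be non-zero, and pass to a log resolution of the divisors of $\sigma$ and the $s_j$. In a coordinate polydisc substitute $|z_i|^2=e^{-sv_i}$. The contribution of the polydisc to $\Vert\sigma\Vert^2_{tU_s}$ is then at most
\[ Cs^n\int_{\mathbf{R}^n_+}e^{-s\,(A_M(v)+v(\sigma)+t\phi_\lambda(v))}\,dv, \]
where $v$ also denotes the monomial valuation with weights $v_i$. The expression in parentheses is at least $tE^{\NA}$, and it is also at least $A_M(v)-C$. So $\Vert\sigma\Vert^2_{tU_s}\leq Cs^ne^{-tE^{\NA}s}$ for $s\geq1$, and \eqref{eq:growth} shows that $\sigma\in V$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
We first express the Ding functional in terms of the $D^t_\Xi$. We then show that approximate critical points are compact when $t\notin\Gamma$, and use this to compare the sublevel sets of the Ding functional with $\Sigma_t$.

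\subsection{The Ding functional as a minimum}
A \emph{presentation} of a volume form $\mu$ consists of a line bundle $B$, a metric $h$ with curvature at least $T\omega_0$ for some $T>t$, and sections $\sigma_1,\ldots,\sigma_r\in W$, such that
\[ \mu=\sum_a|\sigma_a|^2_h. \]
Every $\mu$ has a presentation with $B=mA$, for all large $m$. Indeed, choose sections $\rho_i$ generating $K_M+A$, and let the $\sigma_a$ be all the products $\rho_ie_{j_1}\cdots e_{j_{m-1}}$. Then $h=h_1\otimes h_A^{m-1}$, where $h_1=\mu/\sum|\rho_i|^2$ is a fixed smooth metric on $A$. The curvature of $h$ is at least $(m-C)\omega_0$, and $C$ is uniform as $\mu$ varies in a $C^2$-compact set of volume forms.

Given a presentation, consider the affine space
\[ \mathbf{A}=\Big\{\Xi:W\to\CC^r\,:\,\sum_a\Xi_a(\sigma_a)=1\Big\}. \]
For $\phi\in\EE^1$ let $\nu_\phi$ be the probability measure on the right hand side of \eqref{eq:MA}, and define $\Xi_\phi\in\mathbf{A}$ by
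\[ (\Xi_\phi)_a(\sigma)=\frac{\langle\sigma,\sigma_a\rangle_{t\phi}}{\int_Me^{-t\phi}\mu}=\int_M\frac{\sigma\,\overline{\sigma_a}}{\sum_b|\sigma_b|^2}\,d\nu_\phi. \]
The second formula shows that the $\Xi_\phi$ lie in a compact subset of $\mathbf{A}$, independent of $\phi$ and $t$.

\begin{lem}\label{lem:min}
For $\Xi\in\mathbf{A}$ and $\phi\in\EE^1$ we have $\DD^t_\mu(\phi)\leq D^t_\Xi(\phi)$, with equality when $\Xi=\Xi_\phi$. Moreover $\phi$ is a smooth solution of \eqref{eq:MA} if and only if it minimizes $D^t_{\Xi_\phi}$.
\end{lem}
\begin{proof}
For any weight $u$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:CS}
1=\Big|\sum_a\Xi_a(\sigma_a)\Big|^2\leq\Vert\Xi\Vert_u^2\sum_a\Vert\sigma_a\Vert_u^2=\Vert\Xi\Vert^2_u\int_Me^{-u}\mu.
\end{equation}
Equality holds for $u=t\phi$ and $\Xi=\Xi_\phi$. This proves the first claim. From now on let $\Xi=\Xi_\phi$.

Suppose that $\phi$ is a smooth solution, and let $\phi_s$ be the geodesic from $\phi$ to some $\psi\in\HH$. The concavity of $E$ gives $E(\phi_s)-E(\phi)\leq\int(\phi_s-\phi)\,d\nu_\phi$. Since $|\phi_s-\phi|\leq Cs$, we get
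\[ D^t_\Xi(\phi_s)\geq\DD^t_\mu(\phi_s)\geq\DD^t_\mu(\phi)-O(s^2)=D^t_\Xi(\phi)-O(s^2). \]
As $D^t_\Xi(\phi_s)$ is convex in $s$, it follows that $D^t_\Xi(\psi)\geq D^t_\Xi(\phi)$.

Conversely suppose that $\phi$ minimizes $D^t_\Xi$. Let $f$ be continuous, and let $P(\phi+sf)$ be the largest $\omega_0$-psh function below $\phi+sf$. The dual norm is increasing in the weight, so
\[ \log\Vert\Xi\Vert^2_{t(\phi+sf)}-tE(P(\phi+sf))\geq D^t_\Xi(P(\phi+sf))\geq D^t_\Xi(\phi), \]
with equality at $s=0$. The first term on the left is differentiable in $s$. By \eqref{eq:CS} it touches $-\log\int e^{-t(\phi+sf)}\mu$ from above at $s=0$, so its derivative there is $t\int f\,d\nu_\phi$. The derivative of $E(P(\phi+sf))$ at $s=0$ is $\int f\,\MA(\phi)$, by \cite[Section 4]{BBGZ}. Hence $\MA(\phi)=\nu_\phi$. The density of $\nu_\phi$ is in $L^2$, so $\phi$ is continuous by Ko\l odziej~\cite{Kol}, and then it is a smooth K\"ahler potential by Sz\'ekelyhidi-Tosatti~\cite{ST}.
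\end{proof}

\subsection{Compactness}
In view of Lemma~\ref{lem:min}, we regard $\phi$ as an approximate solution if it almost minimizes $D^t_{\Xi_\phi}$. Let $t_j\to t$ and $\mu_j\to\mu$ smoothly. Choose $m>t+n+1$ so large that $\mu$ and the $\mu_j$, for large $j$, have presentations with $B=mA$, $T=t+1$ and the same sections $\sigma_a$. A subscript $j$ will indicate objects defined using $t_j$ and $\mu_j$.

\begin{prop}\label{prop:PS}
Suppose that $t\notin\Gamma$. Let $\phi_j\in\HH$ satisfy $\sup\phi_j=0$, and let $\Xi_j=\Xi_{\phi_j}$. Assume that
\[ -C\leq\DD_j(\phi_j)\leq g_j(\Xi_j)+\epsilon_j,\qquad\epsilon_j\to0. \]
Then $J(\phi_j)$ is bounded, and every $L^1$-limit of the $\phi_j$ is a smooth solution of \eqref{eq:MA}.
\end{prop}
\begin{proof}
After passing to a subsequence, $\Xi_j\to\Xi\in\mathbf{A}$. Write $D_j$ for the functional defined by $\Xi_j$, $t_j$ and $\mu_j$, so that $D_j(\phi_j)=\DD_j(\phi_j)$. For every $\psi\in\HH$ we have
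\begin{equation}\label{eq:limmin}
D^t_\Xi(\psi)=\lim_jD_j(\psi)\geq\limsup_jD_j(\phi_j)\geq-C.
\end{equation}
Thus $\tau(\Xi)\geq t$. Since $t\notin\Gamma_m$, in fact $\tau(\Xi)>t$. On the other hand $D_j(\phi_j)\leq D_j(0)+\epsilon_j$ is bounded above. By Lemma~\ref{lem:threshold}(c), no subsequence can have $J(\phi_j)\to\infty$.

Now suppose that $\phi_j\to\phi$ in $L^1$. By (P2) we have $\phi\in\EE^1$, $\Xi=\Xi_\phi$, and $D^t_\Xi(\phi)\leq\liminf D_j(\phi_j)$. By \eqref{eq:limmin}, $\phi$ minimizes $D^t_{\Xi_\phi}$, and Lemma~\ref{lem:min} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
By Lemma~\ref{lem:min}, Proposition~\ref{prop:PS} applies with $\epsilon_j=0$, so $J(\phi_j)$ is bounded. By (P2) the densities of the $\MA(\phi_j)$ are bounded in $L^2$, and so the $\phi_j$ are uniformly bounded by \cite{Kol}. The Aubin-Yau Laplacian estimate, followed by the Evans-Krylov and Schauder estimates, then bounds all of their derivatives.
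\end{proof}

\subsection{Sublevel sets}
If there is no solution, then compact families of potentials can be pushed down to any level. The deformation moves along geodesics, so we do not need a gradient flow.

\begin{prop}\label{prop:deform}
Suppose that $t\notin\Gamma$, and that \eqref{eq:MA} has no solution. For each $a\in\mathbf{R}$ there is an $\epsilon>0$ with the following property. If $|t'-t|<\epsilon$, then the set $\{\DD^{t'}_\mu<a\}\subset\HH$ is non-empty, and every continuous map into it from a compact metric space is null-homotopic in it.
\end{prop}
\begin{proof}
Use a presentation of $\mu$ as in Proposition~\ref{prop:PS}. That proposition shows that there is an $\epsilon>0$ such that
\[ g_{t'}(\Xi_\phi)<\DD^{t'}_\mu(\phi)-\epsilon\qquad\text{whenever }|t'-t|<\epsilon\text{ and }\DD^{t'}_\mu(\phi)\geq a-1, \]
since otherwise we would obtain a solution. Fix such a $t'$, and write $\DD=\DD^{t'}_\mu$. As $g_{t'}(\Xi_\phi)\leq\DD(\phi)$ always holds, for every $\phi\in\HH$ we have
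\[ g_{t'}(\Xi_\phi)<f(\phi):=\max\{\DD(\phi)-\epsilon,\ a-1\}. \]

Let $S'$ be a compact metric space, and $\phi:S'\to\HH$ a continuous map. By Lemma~\ref{lem:select} there is a continuous $\psi:S'\to\HH$ with $D^{t'}_{\Xi_{\phi(x)}}(\psi(x))<f(\phi(x))$. Lemma~\ref{lem:min} then gives $\DD(\psi(x))<f(\phi(x))$. The geodesics from $\phi(x)$ to $\psi(x)$ form a homotopy, along which, by convexity,
\[ \DD\leq D^{t'}_{\Xi_{\phi(x)}}\leq\max\{\DD(\phi(x)),\ a-1\}. \]
Repeating this finitely many times, we deform $\phi$ to a map into $\{\DD<a\}$. Points that start in $\{\DD<a\}$ stay in this set throughout the deformation.

Taking $S'$ to be a point shows that $\{\DD<a\}$ is non-empty. A map $S\to\{\DD<a\}$ extends to a map from the cone $S'$ over $S$ into the convex set $\HH$. Deforming this extension gives the required null-homotopy.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
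We have already seen that $\Gamma$ is a well-ordered subset of $[\delta(\alpha),\infty)$. Suppose that $t\notin\Gamma$, and that \eqref{eq:MA} has no solution for some $\mu$. Let $B$ be any $t$-admissible line bundle. We must show that $\Sigma_t$ is contractible.

Choose a metric $h$ on $B$ with curvature at least $T\omega_0$, where $T>t$, and a basis $\sigma_a$ of $W$. Since $K_M+B$ is basepoint free, these form a presentation of a volume form $\mu_0=\sum|\sigma_a|_h^2$. Below, $\mathbf{A}$ and $\Xi_\phi$ refer to this presentation. The basis identifies $\mathbf{A}$ with the endomorphisms of $W$ of trace one. For all $t'$ we have
\[ |\DD^{t'}_\mu-\DD^{t'}_{\mu_0}|\leq C_0:=\sup|\log(\mu/\mu_0)|. \]

Let $\mathbf{B}\subset\mathbf{A}$ be a closed ball containing all of the $\Xi_\phi$, and let $S=\Sigma_t\cap\mathbf{B}$. By Proposition~\ref{prop:closed}, $\Sigma_t$ is an affine variety. We use two standard facts about semialgebraic sets (see \cite[Chapter 9]{BCR}). First, $S$ is a deformation retract of $\Sigma_t$ if the ball is large enough, which we assume. Second, $S$ is a retract of an open neighborhood $\mathcal{N}$ in $\mathbf{B}$. If $S$ is empty we take $\mathcal{N}$ to be empty.

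We claim that there is an $a\in\mathbf{R}$ such that for all $t'$ sufficiently close to $t$,
\begin{equation}\label{eq:nbhd}
\{\Xi\in\mathbf{B}\,:\,g_{t'}(\Xi)<a\}\subset\mathcal{N}.
\end{equation}
If not, there are $t_j\to t$, $\Xi_j\in\mathbf{B}\setminus\mathcal{N}$ and $\phi_j\in\HH$ with $D^{t_j}_{\Xi_j}(\phi_j)\to-\infty$. Then $J(\phi_j)\to\infty$ by (P2). By Lemma~\ref{lem:threshold}(c) any limit of the $\Xi_j$ lies in $S$, which is impossible since $\mathcal{N}$ is open.

Fix $t'\in(t,T)$ so close to $t$ that \eqref{eq:nbhd} holds, and Proposition~\ref{prop:deform} applies at the level $a-C_0$. Let
\[ \mathcal{U}=\{\phi\in\HH\,:\,\DD^{t'}_\mu(\phi)<a-C_0\}. \]
For $\phi\in\mathcal{U}$ we have $g_{t'}(\Xi_\phi)\leq\DD^{t'}_{\mu_0}(\phi)<a$, where $\Xi_\phi$ is defined using $t'$. So $\phi\mapsto\Xi_\phi$ is a continuous map from $\mathcal{U}$ to $\mathcal{N}$. Since $\mathcal{U}$ is non-empty, so is $S$.

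On $S$ we have $\tau\leq t<t'$, and so $g_{t'}=-\infty$. Lemma~\ref{lem:select} gives a continuous map $\psi:S\to\HH$ with
\[ D^{t'}_\Xi(\psi(\Xi))<a-2C_0. \]
By Lemma~\ref{lem:min} it takes values in $\mathcal{U}$, where it is null-homotopic by Proposition~\ref{prop:deform}. Hence the map $\Xi\mapsto\Xi_{\psi(\Xi)}$ from $S$ to $\mathcal{N}$ is null-homotopic.

Finally, this map is homotopic in $\mathcal{N}$ to the inclusion of $S$. Indeed, fix $\Xi\in S$ and write $\psi=\psi(\Xi)$. The inequality $D^{t'}_{\Xi'}(\psi)<a$ holds for $\Xi'=\Xi$ and for $\Xi'=\Xi_\psi$. It is an upper bound on a norm of $\Xi'$, so it also holds on the segment between them. By \eqref{eq:nbhd} this segment lies in $\mathcal{N}$.

The inclusion $S\to\mathcal{N}$ is therefore null-homotopic. Composing with the retraction, we find that $S$ is contractible, and hence so is $\Sigma_t$. \qed

\section{Examples}\label{sec:examples}
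We begin with a numerical form of the criterion, which takes the place of the degree formula of Chen-Lin~\cite{CL}. Let $B$ be $t$-admissible. For $r\geq1$ let $\mathcal{G}_r$ be the set of codimension $r$ subspaces $V\subset W$ with $\tau(V)\leq t$. It is a closed subvariety of the Grassmannian by Proposition~\ref{prop:closed}.

\begin{prop}\label{prop:euler}
The Euler characteristic of $\Sigma_t$ satisfies
\[ 1-\chi(\Sigma_t)=1+\sum_{r\geq1}(-1)^r\chi(\mathcal{G}_r). \]
In particular, if this number is non-zero and $t\notin\Gamma$, then \eqref{eq:tKE} has a solution for every $\beta$.
\end{prop}
\begin{proof}
The endomorphisms of rank $r$ in $\Sigma_t$ form a fiber bundle over $\mathcal{G}_r$. The fiber over $V$ consists of the $\Xi$ with kernel $V$ and trace one. Choose a basis of $W$ that contains a basis of $V$. The diagonal torus acts on the fiber by conjugation, with fixed locus $\{x\in(\CC^*)^r:\sum x_i=1\}$. So the fiber has Euler characteristic $(-1)^{r-1}$. The formula follows from the additivity and multiplicativity of the Euler characteristic of complex varieties.
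\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We start with (b). Choose a $G$-linearized $t$-admissible line bundle $B$, with an invariant metric of curvature at least $T\omega_0$, where $T>t$. Then $G$ acts on $\Sigma_t$ by conjugation. Suppose that $\Sigma_t$ is contractible. By Smith's theorem (see \cite[Chapter III]{Bre}), a finite $p$-group acting on a finite dimensional contractible space has a fixed point. So there is a $G$-invariant subspace $V\subsetneq W$ with $\tau(V)\leq t$. Let the components of $\Xi$ be a basis of the annihilator of $V$, orthonormal for an invariant inner product. For $t'\in(t,T)$ the functional $D=D^{t'}_\Xi$ is then $G$-invariant and unbounded below.

We claim that $D$ is also unbounded below on the invariant potentials. The group $G$ has a chain of subgroups, each normal of index $p$ in the next. Let $G_0\subset G_1$ be one step of the chain, let $\gamma\in G_1\setminus G_0$, and let $\phi\in\HH$ be $G_0$-invariant. The geodesics from $(\gamma^i)^*\phi$ to $(\gamma^{i+1})^*\phi$, for $0\leq i<p$, form a closed loop of $G_0$-invariant potentials on which $D\leq D(\phi)$. Parametrize it by the unit circle, so that rotation by $2\pi/p$ corresponds to $\gamma^*$, and extend it to the disc by (P1). The value $\Phi_0$ at the center is $G_1$-invariant, and $D(\Phi_0)\leq D(\phi)$ by (P4). The claim follows by induction along the chain.

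By \eqref{eq:DgeqDing} we now have $\delta_G(\alpha)\leq t'$ for all $t'\in(t,T)$, contrary to our assumption. So $\Sigma_t$ is not contractible, and Theorem~\ref{thm:main} applies.

For (a), take $\omega_0$ and $\mu_0=\omega_0^n$ to be translation invariant. Let $q=2^k$, and let $G$ be the kernel of the multiplication map $[q]:M\to M$. Since $[q]^*\omega_0=q^2\omega_0$, the $G$-invariant elements of $\HH$ are the functions $\phi=q^{-2}[q]^*\psi$ with $\psi\in\HH$. For these we have $\DD^t_{\mu_0}(\phi)=\DD^{t/q^2}_{\mu_0}(\psi)$. Hence $\delta_G(\alpha)=q^2\delta(\alpha)$. This exceeds $t$ for large $k$, and we can apply (b).

For (c), let $\omega_0$ be the Fubini-Study metric in $c_1(\PP^n)$, and let $1\leq t<\frac{n+2}{n+1}$. Take $B=\mathcal{O}(n+2)$ with its standard metric. Then $W$ is the space of linear forms, and $\mu_0=\sum|z_i|_h^2$ is a multiple of $\omega_0^n$. The potential $0$ solves \eqref{eq:MA} for $\mu_0$ and every exponent, and the corresponding $\Xi_0$ is a multiple of the identity. By Lemma~\ref{lem:min}, the zero subspace has threshold at least $\frac{n+2}{n+1}$.

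We claim that all other proper subspaces have threshold at most $1$. By symmetry and monotonicity it is enough to consider $V=\CC z_0$. The potentials
\[ \phi_s=(n+1)\log\frac{|z_0|^2+e^{-s}\sum_{i\geq1}|z_i|^2}{\sum_{i\geq0}|z_i|^2} \]
define K\"ahler-Einstein metrics, so they solve \eqref{eq:MA} for $\mu_0$ with exponent $1$. By Lemma~\ref{lem:min}, $\DD^1_{\mu_0}(\phi_s)\leq D^1_{\Xi_{\phi_s}}(0)\leq C$. As $s\to\infty$, the measures $\MA(\phi_s)$ converge to the Fubini-Study measure of the hyperplane $z_0=0$. In particular $J(\phi_s)\to\infty$ by (P2), and $\Vert z_i\Vert^2_{\phi_s}\geq C^{-1}\int e^{-\phi_s}\mu_0$ for $i\geq1$. The $z_i$ are orthogonal for these norms. So if $\Xi$ has kernel $V$, then $D^1_\Xi(\phi_s)\leq\DD^1_{\mu_0}(\phi_s)+C$ is bounded above. Lemma~\ref{lem:threshold}(c) proves the claim.

Thus $\mathcal{G}_r$ is the whole Grassmannian for $1\leq r\leq n$, while $\mathcal{G}_{n+1}$ is empty. Proposition~\ref{prop:euler} gives
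\[ 1-\chi(\Sigma_t)=\sum_{r=0}^n(-1)^r\binom{n+1}{r}=(-1)^n, \]
so $\Sigma_t$ is not contractible.
\end{proof}

The last example shows that the assumption $t\notin\Gamma$ is needed in Theorem~\ref{thm:main}. We saw that $\Sigma_1$ is not contractible on $\PP^n$. Let $\beta=dd^cf$, where $f$ is a non-constant Fubini-Study Hamiltonian with holomorphic gradient field $\xi$. If $\Ric(\omega)=\omega+\beta$, then the vanishing of the Futaki invariant of $\PP^n$ gives $\int\xi(f)\,\omega^n=0$. This is impossible, since $\xi(f)=|\partial f|^2_{\omega_0}$.

The topological assumption is needed as well, and it is sharp whenever $\beta$ can be chosen positive. Suppose that $c_1(M)-t\alpha$ is a K\"ahler class. Then $B=-K_M$ is $t$-admissible and $W=\CC$, so $\Sigma_t$ is empty for $t<\delta(\alpha)$ and is a point otherwise. If $\beta>0$, then $\mu$ has a presentation with this $B$ and a single section. By Lemma~\ref{lem:min} any solution then minimizes $\DD^t_\mu$, so there is none for $t>\delta(\alpha)$. For general $\alpha$ and $t$ we do not know whether the contractibility of $\Sigma_t$ implies that some $\beta$ admits no solution.

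\begin{thebibliography}{99}

\bibitem{BBGZ} R. J. Berman, S. Boucksom, V. Guedj, and A. Zeriahi, \emph{A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 179--245.

\bibitem{BBJ} R. J. Berman, S. Boucksom, and M. Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021), 605--652.

\bibitem{Ber09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem{BL} B. Berndtsson and L. Lempert, \emph{A proof of the Ohsawa-Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan \textbf{68} (2016), 1461--1472.

\bibitem{BP} B. Berndtsson and M. P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008), 341--378.

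\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BHJ} S. Boucksom, T. Hisamoto, and M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. \textbf{21} (2019), 2905--2944.

\bibitem{Bre} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem{CL} C.-C. Chen and C.-S. Lin, \emph{Topological degree for a mean field equation on Riemann surfaces}, Comm. Pure Appl. Math. \textbf{56} (2003), 1667--1727.

\bibitem{Chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. \textbf{56} (2000), 189--234.

\bibitem{CDS} X. X. Chen, S. Donaldson, and S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. \textbf{28} (2015), 183--278.

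\bibitem{DZ} T. Darvas and K. Zhang, \emph{Demailly-Koll\'ar continuity on klt pairs, and applications to alpha and delta invariants}, arXiv:2608.23505.

\bibitem{DSz} V. Datar and G. Sz\'ekelyhidi, \emph{K\"ahler-Einstein metrics along the smooth continuity method}, Geom. Funct. Anal. \textbf{26} (2016), 975--1010.

\bibitem{Dem} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem{Ding} W. Ding, \emph{Remarks on the existence problem of positive K\"ahler-Einstein metrics}, Math. Ann. \textbf{282} (1988), 463--471.

\bibitem{DJLW} W. Ding, J. Jost, J. Li, and G. Wang, \emph{Existence results for mean field equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{16} (1999), 653--666.

\bibitem{Dj} Z. Djadli, \emph{Existence result for the mean field problem on Riemann surfaces of all genuses}, Commun. Contemp. Math. \textbf{10} (2008), 205--220.

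\bibitem{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. (2) \textbf{70} (2018), 511--521.

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, European Mathematical Society, 2017.

\bibitem{Kis} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978), 137--148.

\bibitem{Kol} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. \textbf{180} (1998), 69--117.

\bibitem{LS} Y. Y. Li and I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. \textbf{43} (1994), 1255--1270.

\bibitem{RS} J. Ross and G. Sz\'ekelyhidi, \emph{Twisted K\"ahler-Einstein metrics}, Pure Appl. Math. Q. \textbf{17} (2021), 1025--1044.

\bibitem{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

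\bibitem{Sk} H. Skoda, \emph{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 545--579.

\bibitem{ST} G. Sz\'ekelyhidi and V. Tosatti, \emph{Regularity of weak solutions of a complex Monge-Amp\`ere equation}, Anal. PDE \textbf{4} (2011), 369--378.

\bibitem{Zh} K. Zhang, \emph{A quantization proof of the uniform Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc. \textbf{26} (2024), 4763--4778.

\end{thebibliography}

\end{document}
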